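\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Generalized SQG patches on the half-plane]{Finite-time singularity for generalized SQG patches on the half-plane: the full range $0<\alpha<1$ and the Osgood threshold}
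\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study patch solutions of the inviscid generalized SQG equation on the half-plane, with velocity $u=\nabla^\perp(-\Delta)^{-1}m(\Lambda)\theta$ and a symbol $m$ of any growth index in $[0,1)$. We prove local well-posedness in an $H^2$ class whose curvature is weighted by the distance to the wall. We then construct smooth patches that become singular in finite time whenever
\[
\int_2^\infty\frac{\dd r}{r(\log r)m(r)}<\infty .
\]
This covers the $\alpha$-SQG equation for every $0<\alpha<1$. Local well-posedness with blow-up was previously known for $\alpha\le\frac13$ in the case of patches, and for $\alpha\le\frac12$ in the case of locally Lipschitz solutions. The main new tool is an inequality for the first moments of the region left empty by the patches.

Conversely, if the integral diverges and $m(r)=o(\log r)$, we show that all $H^2$ patches are globally regular, including those that touch the wall. This proves a conjecture of Miao, Tan, Xue and Xue.
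\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the inviscid generalized surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:main}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1}m(\Lambda)\theta,\qquad \theta|_{t=0}=\theta_0,
\end{equation}
on the half-plane $\RR^2_+=\RR\times(0,\infty)$, where $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Lambda=(-\Delta)^{1/2}$. The scalar $\theta$ is always extended oddly in $x_2$, so that $u_2=0$ on the wall $\{x_2=0\}$. We write $\bar x=(x_1,-x_2)$. The Biot--Savart law has the form
\begin{equation}\label{eq:BS}
u=K*\theta,\qquad K(x)=\frac{(x_2,-x_1)}{|x|^2}\,G(|x|).
\end{equation}
We make two hypotheses on the symbol.
\begin{itemize}
\item[(\textbf{H}1)] $m\in C^5(0,\infty)$, $m>0$, $m'\ge0$, and $|m^{(k+1)}(r)|\le Cr^{-k}m'(r)$ for $k=1,\dots,4$ and $r>0$.
\item[(\textbf{H}2)] The limit $\alpha_0=\lim_{r\to\infty}rm'(r)/m(r)$ exists and lies in $[0,1)$.
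\end{itemize}
Examples are the Euler equation ($m=1$), the $\alpha$-SQG equation ($m=r^\alpha$, $0<\alpha<1$), and the intermediate models $m=\log^\beta(1+r)$ and $m=\log^\beta\log(e+r)$.

\subsection{Global regularity versus finite-time singularity}
Slightly supercritical Euler equations were introduced by Chae, Constantin and Wu \cite{CCW}. Their behavior is tied to the Osgood condition
\begin{equation}\label{eq:osg}
\int_2^\infty\frac{\dd r}{r(\log r)m(r)}<\infty .
\end{equation}
When \eqref{eq:osg} fails, Elgindi \cite{Elg} proved, under mild assumptions on $m$, that patches in the whole plane stay regular, with a small loss in the H\"older exponent; see also Tan, Xue and Xue \cite{TXX}.

When \eqref{eq:osg} holds, Miao, Tan, Xue and Xue \cite{MTXX} constructed $H^2$ patches on the half-plane that become singular in finite time. They require $\alpha_0<\frac13$, together with further asymptotic conditions on the derivatives of $m$. They conjectured that global regularity holds on the half-plane when \eqref{eq:osg} fails.

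\subsection{Patch solutions}
A patch solution has the form $\theta=\sum_{k=1}^Na_k\mathbf 1_{D_k(t)}$. Euler patches stay regular in the plane \cite{Che,BC} and in the half-plane \cite{KRYZ}. For the local theory of $\alpha$-SQG patches in the plane we refer to \cite{Gan,GP,CS}, and to \cite{Mag} for general radial kernels.

Singularity formation for $\alpha$-SQG patches on the half-plane was discovered by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ,KYZ} for $\alpha<\frac1{12}$. (All ranges are quoted in the normalization $m=r^\alpha$.) Gancedo and Patel \cite{GP} reached $\alpha<\frac13$. Jeon and Zlato\v s \cite{JZ} reached $\alpha\le\frac13$ in the more general setting of touching patches in the plane. Zlato\v s \cite{Zla} proved local well-posedness and blow-up for locally Lipschitz solutions when $\alpha\le\frac12$. His argument also excludes global patch solutions for suitable data in that range, but no local theory for such data was available beyond $\frac13$.

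There are two obstacles to going further. First, $H^2$ regularity can be lost instantly at the wall when $\alpha>\frac13$, as pointed out in \cite{JZ}. Second, all these blow-up proofs use a pointwise barrier, and even the refined estimates of \cite{Zla} stop working at $\alpha\approx0.51$.

\subsection{Main results}
Fix strengths $a_k\ne0$ and let $\TT=\RR/\mathbb Z$. A \emph{configuration} $z=(z_1,\dots,z_N)$ consists of counterclockwise constant-speed parametrizations $z_k\in H^2(\TT)$ of the boundaries of Jordan domains $D_k\subset\RR^2_+$ with disjoint closures. The boundaries may touch the wall. For $0\le q<1$ put
\begin{gather*}
E_q(z)=\sum_k\int_{\partial D_k}\frac{\kappa^2}{x_2^{2q}}\,\dd s,\qquad \|z\|_q=E_q(z)+\cB(z),\\
\cB(z)=\|z\|_{C^1}+\sum_k\sup_{\zeta\neq\eta}\frac{|\zeta-\eta|}{|z_k(\zeta)-z_k(\eta)|}+\sum_{j\ne k}\frac1{\operatorname{dist}(D_j,D_k)}.
\end{gather*}
Here $\kappa$ is the curvature. It vanishes a.e.\ on the part of $\partial D_k$ lying on the wall, and the integrand is set to zero there.

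\begin{definition}
An \emph{$H^2_q$ patch solution} on $[0,T]$ is a family of configurations $z(t)$ such that $z\in W^{1,\infty}(0,T;H^1(\TT))$, $\sup_t\|z(t)\|_q<\infty$, and $\partial_tz_k-u(z_k,t)$ is tangent to $\partial D_k(t)$. Here $u$ is generated by $\theta=\sum a_k\mathbf 1_{D_k(t)}$. Solutions with the same domains $D_k(t)$ are identified.
\end{definition}

For $q=0$ these are the usual $H^2$ patches. We call $q$ \emph{admissible} if $\alpha_0<q<1$, or if $q=0$ and $\alpha_0<\frac13$.

\begin{theorem}\label{thm:1}
Assume \textup{(\textbf H1)--(\textbf H2)} and let $q$ be admissible.
\begin{itemize}
\item[(i)] Every configuration $z^0$ with $\|z^0\|_q<\infty$ generates a unique $H^2_q$ patch solution on a maximal interval $[0,T^*)$, with $T^*>0$. If $T^*<\infty$, then $\|z(t)\|_q\to\infty$ as $t\to T^*$.
\item[(ii)] If \eqref{eq:osg} holds, which is automatic when $\alpha_0>0$, then there is a pair of patches with $C^\infty$ boundaries and $\|z^0\|_q<\infty$ for which $T^*<\infty$.
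\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:2}
Assume \textup{(\textbf H1)--(\textbf H2)}. Suppose that \eqref{eq:osg} fails and that $m(r)=o(\log r)$ as $r\to\infty$. Then $T^*=\infty$ for every $q\in[0,1)$ and every configuration with $\|z^0\|_q<\infty$.
\end{theorem}

\begin{remark}[The Osgood threshold]
The case $q=0$ of Theorem \ref{thm:1} contains Theorems 1 and 2 of \cite{MTXX}. In the regime $\alpha_0=0$, that paper assumes that $r(\log r)m'(r)/m(r)$ has a finite limit. If the limit is positive, then \eqref{eq:osg} holds. If it is zero, then $m=o(\log r)$. Hence, for those symbols, \emph{some $H^2$ patch solution becomes singular in finite time if and only if \eqref{eq:osg} holds.}
\end{remark}

\begin{remark}[Scope]
The breakdown in Theorem \ref{thm:1}(ii) is not caused by the choice of weight. By Theorem \ref{thm:weak} below, in \emph{every} odd weak solution with the same data and with $0\le\theta\le1$ for $x_1>0$ and no increase of mass, the two patches meet at the origin in finite time. We do not determine which term of $\|z\|_q$ diverges.

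For $m=r^\alpha$ with $\alpha\ge1$, the velocity is unbounded wherever a patch lies along the wall. Thus $0<\alpha<1$ is the whole range in which the above problem makes sense for such patches, and we claim nothing for $\alpha\ge1$. We also do not know whether the condition $m=o(\log r)$ can be removed from Theorem \ref{thm:2}. It is not needed for the collision dichotomy in Theorem \ref{thm:weak}.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:kernel} derives the properties of $G$. Section \ref{sec:local} proves Theorem \ref{thm:1}(i), with two estimates deferred to Appendix \ref{sec:app}. The weight can be propagated because the fields of a curve and of its mirror image partially cancel near the wall.

Section \ref{sec:sing} proves Theorem \ref{thm:1}(ii). We use the odd configuration of \cite{KRYZ}, but follow the \emph{hole} $1-\theta$ in the first quadrant. The singular part of its self-interaction is antisymmetric and drops out of its first moments. What remains drives the hole away from the corner. The antisymmetry was used by Iftimie, Sideris and Gamblin \cite{ISG} for the moments of Euler vorticity in a quadrant. Here it is applied to the hole and iterated over dyadic scales.

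Section \ref{sec:global} proves Theorem \ref{thm:2}.

Throughout, $\chi$ is a smooth nonincreasing function equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and $\cM$ is the Hardy--Littlewood maximal operator.

\section{The kernel function}\label{sec:kernel}

The Fourier transform of $G(|x|)$ is $\operatorname{div}\big(\xi|\xi|^{-2}m(|\xi|)\big)$. Hence, as in \cite[Lemma 1]{MTXX},
\begin{equation}\label{eq:G}
G(|x|)=\frac{m(0^+)}{2\pi}+\frac1{(2\pi)^2}\int_{\RR^2}e^{ix\cdot\xi}\,\frac{m'(|\xi|)}{|\xi|}\,\dd\xi
\end{equation}
in the sense of distributions. Sections \ref{sec:local} and \ref{sec:sing} use only the following two properties, for some $\alpha\in(0,1)$.
\begin{itemize}
\item[(\textbf{A}1)] $G\in C^2(0,\infty)$ and $|G^{(j)}(\rho)|\lesssim1+\rho^{-\alpha-j}$ for $j=0,1,2$.
\item[(\textbf{A}2)] There is $c_0\in(0,1]$ such that $G>0$ and $-\alpha G\le\rho G'\le2G$ on $(0,c_0]$.
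\end{itemize}

\begin{lemma}\label{lem:G}
Under \textup{(\textbf H1)--(\textbf H2)}, properties \textup{(\textbf A1)--(\textbf A2)} hold for every $\alpha\in(\alpha_0,1)$. Moreover $G(\rho)\approx m(1/\rho)$ for small $\rho$, and
\begin{equation}\label{eq:Gm}
|G(\rho)|+\rho|G'(\rho)|+\rho^2|G''(\rho)|+\int_\rho^1|G'|\lesssim m(1/\rho),\qquad 0<\rho\le1 .
\end{equation}
\end{lemma}

\begin{proof}
By (\textbf H2), $m(r)\lesssim(r/\lambda)^\alpha m(\lambda)$ for $r\ge\lambda\ge1$. Put $\Delta_j=2^jm'(2^j)$. By (\textbf H1), $m'$ is comparable to $m'(2^j)$ on $[2^{j-1},2^{j+1}]$. So for $\lambda\ge1$,
\[
\sum_{2^j\le\lambda}\Delta_j\lesssim m(\lambda),\qquad \Delta_j\lesssim(2^j/\lambda)^\alpha m(\lambda)\quad\text{if }2^j\ge\lambda .
\]
Split the integral in \eqref{eq:G} into smooth dyadic pieces $G_j$ with $|\xi|\approx2^j$. Four integrations by parts give $|G_j^{(k)}(\rho)|\lesssim\Delta_j2^{jk}(1+2^j\rho)^{-4}$ for $k\le2$. Summing with $\lambda=\max\{1,1/\rho\}$ gives \eqref{eq:Gm} and (\textbf A1).

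The symbols $m(\lambda r)/m(\lambda)$ are $O(1+r^\alpha)$ and tend to $r^{\alpha_0}$ as $\lambda\to\infty$. Their kernels $G(\rho/\lambda)/m(\lambda)$ therefore converge as distributions to the kernel of $r^{\alpha_0}$, which is $c\rho^{-\alpha_0}$ with $c>0$. They are bounded in $C^2([\frac12,2])$, so they converge in $C^1([\frac12,2])$. Evaluating at $\rho=1$ shows that $G(\rho)/m(1/\rho)\to c$ and $\rho G'(\rho)/G(\rho)\to-\alpha_0$ as $\rho\to0$.
\end{proof}

\section{Local regularity in the weighted class}\label{sec:local}

In this section $G$ satisfies (\textbf A1).

\subsection{Contour formulation}
For $0<\eps<1$ let
\[
G_\eps(\rho)=(1-\chi(\rho/\eps))G(\rho),\qquad R_\eps(x)=\int_{|x|}^1\frac{G_\eps(\rho)}{\rho}\,\dd\rho .
\]
Then $R_\eps\in C^3(\RR^2)$, and $|\nabla^jR_\eps(x)|\lesssim|x|^{-\alpha-j}$ for $|x|\le1$ and $j\le3$, uniformly in $\eps$. By Green's formula, the velocity generated by a configuration and the kernel $G_\eps$ is
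\begin{equation}\label{eq:contour}
u^\eps(x)=-\sum_ka_k\int_\TT\Big[R_\eps(x-z_k)\,\partial_\zeta z_k+R_\eps(x-\bar z_k)\,\partial_\zeta\bar z_k\Big]\dd\zeta .
\end{equation}
Splitting \eqref{eq:BS} at $|x-y|=1$ shows that $\|u^\eps\|_\infty+\|u\|_\infty\lesssim\|\theta\|_{L^1\cap L^\infty}$.

Along each curve, $s$ denotes arc length and $h=x_2$ the height. We write $\bt=(\cos\vartheta,\sin\vartheta)$, $\bn=(-\sin\vartheta,\cos\vartheta)$, $\kappa=\partial_s\vartheta$ and $h'=\partial_sh=\sin\vartheta$. For a velocity field $u$ put
\[
\lambda=\bt\cdot\partial_su,\qquad \nu=\bn\cdot\partial_su,\qquad F=\bn\cdot\partial_s^2u .
\]
If the curves are transported by a $C^2$ flow, then along particles $\partial_t(\dd s)=\lambda\,\dd s$, $\partial_t\vartheta=\nu$ and $\partial_t\kappa=F-2\lambda\kappa$. Consequently
\begin{equation}\label{eq:dE}
\frac{\dd}{\dd t}E_q=\sum_k\int_{\partial D_k}\Big(2\kappa F-3\lambda\kappa^2-2q\frac{u_2}h\kappa^2\Big)h^{-2q}\,\dd s .
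\end{equation}

\subsection{A priori estimates}
The first lemma is a weighted version of \cite[Lemma 2.2]{KYZ} and \cite[Lemma 7]{GP}.

\begin{lemma}\label{lem:hardy}
Let $\beta_q=(2q+1)/3$, so that $\beta_q\geq q$. Let $\mu=(|\kappa|+h'^2/h)h^{-q}$ where $h>0$, and $\mu=0$ elsewhere. Then
\[
\|\mu\|_{L^2}^2\lesssim E_q,\qquad |h'|\lesssim E_q^{1/3}h^{\beta_q}.
\]
\end{lemma}

\begin{proof}
For $c>0$, integration by parts gives
\[
(1+2q)\int h'^4(h+c)^{-2-2q}\,\dd s=3\int h'^2h''(h+c)^{-1-2q}\,\dd s .
\]
Use $|h''|\le|\kappa|$ and Cauchy--Schwarz, and let $c\to0$. This gives the first bound.

If $h'(s)\ne0$, follow the curve downward from $s$ until $h'$ first vanishes. Integrating over that arc,
\[
\tfrac23|h'(s)|^{3/2}\le\int|h'|^{1/2}|h''|\le\Big(\int|h'|h^{2q}\Big)^{1/2}E_q^{1/2}\le h(s)^{q+1/2}E_q^{1/2}.\qedhere
\]
\end{proof}

The next two propositions are proved in Appendix \ref{sec:app}. The estimate for $F$ is linear in $E_q$, which will matter in Section \ref{sec:global}.

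\begin{proposition}\label{prop:ap}
Let $0\le q\le\beta<1$ and $\alpha<\min\{\beta,2\gamma\}$. Suppose that $E_q(z)<\infty$ and
\begin{equation}\label{eq:low}
\cB(z)\le M,\qquad |h'|\le Mh^\beta,\qquad |\bt(s)-\bt(\sigma)|\le M|s-\sigma|^\gamma .
\end{equation}
Then the field \eqref{eq:contour} satisfies, on every curve,
\[
|\lambda|\le C,\qquad|u^\eps_2|\le Ch,\qquad\|\nu\|_{L^2}^2+\Big|\int\kappa Fh^{-2q}\,\dd s\Big|\le C(1+E_q),
\]
where $C$ depends on $M$ but not on $\eps$ or $E_q$.
\end{proposition}

\begin{proposition}\label{prop:uniq}
If $\alpha<q<1$, two $H^2_q$ patch solutions with the same initial patches coincide.
\end{proposition}

For $q=0$ and $\alpha<\frac13$, uniqueness of $H^2$ patch solutions for kernels satisfying (\textbf A1) is part of \cite[Theorem 3]{MTXX}. We quote it in that case.

\subsection{Local solvability}
By Lemma \ref{lem:G}, the following theorem implies Theorem \ref{thm:1}(i).

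\begin{theorem}\label{thm:loc}
Assume \textup{(\textbf A1)}, and let either $\alpha<q<1$, or $q=0$ and $\alpha<\frac13$. Then the conclusion of Theorem \ref{thm:1}\textup{(i)} holds.
\end{theorem}

\begin{proof}
\emph{Step 1: regularization.} With $G_\eps$ in place of $G$, the kernel is bounded and Lipschitz. Picard iteration for the flow map gives a global patch solution $z^\eps$. By \eqref{eq:contour} its velocity is $C^3$ in $x$, and $u_2^\eps$ is odd in $x_2$. Hence $|u_2^\eps|\lesssim_\eps h$, $|\nu|\lesssim_\eps h+|h'|$ and $|F|\lesssim_\eps h+|h'|+|\kappa|$. Along particles, both $h$ and $h+|h'|+|\kappa|$ thus remain comparable to their initial values. By Lemma \ref{lem:hardy}, $E_q(z^\eps(t))$ is finite and \eqref{eq:dE} is justified.

\emph{Step 2: uniform bounds.} We first record an observation.
\begin{itemize}
\item[$(\star)$] Suppose that the flow stretches arc length by factors in $[M^{-1},M]$, and that $\bt$ is $\gamma$-H\"older with constant $M$. Then there is $c=c(M,\gamma,\cB(z^0))>0$ such that boundary points initially within distance $c$ lie on the same curve and have comparable arc and chord. So $\cB(z^\eps(t))$ is bounded on a finite time interval, provided that particles initially at distance at least $c$ stay uniformly apart.
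\end{itemize}
Consider the largest interval on which $E_q\le E_q(z^0)+1$ and the stretching factors lie in $[\frac12,2]$. The velocity is bounded uniformly in $\eps$, so $(\star)$ applies for $t\le c/(4\|u^\eps\|_\infty)$. By Lemma \ref{lem:hardy}, \eqref{eq:low} then holds with $\beta=\beta_q>\alpha$ and $\gamma=\frac12$. Proposition \ref{prop:ap} and \eqref{eq:dE} bound $|\lambda|$ and $\frac{\dd}{\dd t}E_q$. Therefore $\|z^\eps(t)\|_q$ is bounded uniformly in $\eps$ on some $[0,T]$, where $T>0$ depends only on an upper bound for $\|z^0\|_q$.

\emph{Step 3: compactness.} Suppose $\|z^\eps(t)\|_q$ is uniformly bounded on $[0,T]$. Use constant-speed parametrizations in which $\zeta=0$ follows a particle. Then
\[
\partial_tz^\eps=u^\eps(z^\eps)+w\,\partial_\zeta z^\eps,\qquad w(0)=0,\qquad\partial_\zeta w=\int_\TT\lambda\,\dd\zeta-\lambda .
\]
By Proposition \ref{prop:ap}, $\partial_tz^\eps$ is bounded in $L^\infty(0,T;H^1)$. A subsequence converges in $C([0,T];C^1)$, and the velocities converge uniformly. The bound on $E_q$ passes to the limit by weak lower semicontinuity, applied first with the weight $(h+c)^{-2q}$. The limit is an $H^2_q$ patch solution on $[0,T]$.

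Uniqueness was stated above. The blow-up alternative follows from the dependence of $T$ on $\|z^0\|_q$.
\end{proof}

\section{Finite-time singularity}\label{sec:sing}

In this section $G$ satisfies (\textbf A1)--(\textbf A2).

\subsection{Set-up and statement for weak solutions}
Let $Q=(0,\infty)^2$ and $c_*=c_0/32$. Put
\[
G_0(\rho)=\chi(\rho/c_0)G(\rho),\qquad g(\rho)=\frac{G_0(\rho)}{\rho^2},\qquad R_0(\rho)=\int_\rho^\infty\frac{G_0(s)}s\,\dd s .
\]
By (\textbf A2), $g$ is nonnegative and nonincreasing on $(0,\infty)$. On $(0,c_0]$ the function $\rho^\alpha G$ is nondecreasing, and $G$ takes comparable values at comparable arguments. Integrating, we get for $0<\rho\le\rho'\le c_0/4$
\begin{equation}\label{eq:R0}
G(\rho)\lesssim\int_\rho^{2\rho}\frac{G(s)}s\,\dd s\le R_0(\rho),\qquad \rho R_0(\rho)\lesssim\rho'R_0(\rho').
\end{equation}

An \emph{odd weak solution} is a distributional solution of the transport equation, with velocity \eqref{eq:BS}, which is weak-$*$ continuous in time, odd in $x_1$, and satisfies $0\le\theta\le1$ on $Q$ and $\int_Q\theta\le1$. Its velocity is bounded by a constant depending only on $G$, continuous in $x$, and tangent to $\partial Q$. So the equations for $\theta$ and $1-\theta$ may be tested against Lipschitz functions with compact support in $\overline Q$.

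\begin{theorem}\label{thm:weak}
\textup{(i)} Suppose $\int_0\frac{\dd\rho}{\rho R_0(\rho)}<\infty$. There is $C=C(G)$ with the following property. Let $X_0>0$ be sufficiently small, and set
\[
T_*=C\int_0^{CX_0}\frac{\dd\rho}{\rho R_0(\rho)} .
\]
If $\theta$ is an odd weak solution on $[0,T_*]$ with $\theta_0=1$ on $(X_0,3c_*)\times(0,3c_*)$, then
\[
\theta(x,T_*)=1\quad\text{for a.e. $x$ with }0<x_2<x_1<2c_* .
\]
\textup{(ii)} If the integral diverges, then an odd weak solution that vanishes initially on a strip $\{|x_1|<X_0\}$ vanishes on some such strip at every later time.
\end{theorem}

For the $\alpha$-SQG equation, $T_*\approx X_0^\alpha$. Part (i) also applies to smooth data, in which case every odd weak solution is discontinuous at the origin at time $T_*$.

\subsection{Estimates on the velocity field}
For $f\in L^\infty(Q)$, let $U[f]$ be the velocity generated by the kernel $G_0$ and the extension of $f$ that is odd in both variables.

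\begin{lemma}\label{lem:moment}
For $x\in Q$ we have $(U_2-U_1)[1](x)\ge4|x|R_0(|x|)$. If $f\in L^1(Q)$ and $0\le f\le1$, then
\begin{equation}\label{eq:moment}
\int_Qf\,(U_2-U_1)[1-f]\,\dd x\ge2\int_Qf(x)\,|x|R_0(|x|)\,\dd x .
\end{equation}
\end{lemma}

\begin{proof}
We have $U_2[f](x)=\int_Q(K^a+K^s)(x,y)f(y)\,\dd y$, where
\begin{align*}
K^a(x,y)&=(y_1-x_1)\big[g(|x-y|)-g(|x-\bar y|)\big],\\
K^s(x,y)&=(y_1+x_1)\big[g(|x+\bar y|)-g(|x+y|)\big].
\end{align*}
The kernel $K^a$ is antisymmetric, and $K^s\ge0$ because $|x+\bar y|\le|x+y|$. Since $R_0'=-\rho g$, integrating first in $y_1$ gives
\[
\int_QK^a(x,y)\,\dd y=\int_QK^s(x,y)\,\dd y=\int_{-x_2}^{x_2}R_0\Big(\sqrt{x_1^2+s^2}\Big)\dd s\ge2x_2R_0(|x|).
\]
Thus $U_2[1]\ge4x_2R_0(|x|)$. All the integrals converge absolutely, so $\iint f(x)f(y)K^a=0$. Also $\iint f(x)(1-f(y))K^s\ge0$. It follows that
\[
\int_Qf\,U_2[1-f]\,\dd x\ge\int_Qf(x)\int_QK^a(x,y)\,\dd y\,\dd x\ge2\int_Qf(x)\,x_2R_0(|x|)\,\dd x .
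\]
Exchanging the two coordinates gives the same bounds for $-U_1$, with $x_1$ in place of $x_2$. Add them and use $x_1+x_2\ge|x|$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $0\le f\le1$ be supported in $\overline Q\cap\{|y|\le4c_*\}$. Let $0<|x|\le c_*$ and $0<\eta\le1$. If $\int_{|y|<\rho}f\le\eta\rho^2$ for all $\rho\ge|x|$, then
\[
|U[f](x)|\lesssim\eta^{(1-\alpha)/2}|x|R_0(|x|).
\]
\end{lemma}

\begin{proof}
For $|y|\le2|x|$ we have $|K(x-y)|\lesssim G(|x|)|x|^\alpha|x-y|^{-1-\alpha}$. The extension of $f$ is bounded by $1$ and has mass $O(\eta|x|^2)$ in this disc. By rearrangement, the disc contributes $O\big(G(|x|)|x|^\alpha(\sqrt\eta|x|)^{1-\alpha}\big)$.

On $\{|y|>2|x|\}$ we may subtract $K(-y)$, because $K$ is odd and the extension is even under $y\mapsto-y$. There $|K(x-y)-K(-y)|\lesssim|x|G(|y|)/|y|^2$. Summing over dyadic annuli gives the bound $C\eta|x|\sum_jG(2^j|x|)$, the sum being over $|x|\le2^j|x|\le4c_*$. Now apply \eqref{eq:R0} to both contributions.
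\end{proof}

\subsection{The singularity analysis}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
\emph{Step 1: localization.} Let $B=(0,2c_*)^2$ and $\varphi=(1-\theta)\mathbf 1_B$. Then $u=U[1-\varphi]+v$. The remainder $v$ is generated by the kernel $G-G_0$ acting on $\theta$, and by $G_0$ acting on $-(1-\theta)\mathbf 1_{Q\setminus B}$. It is Lipschitz on $\{|x|\le c_*\}$ and vanishes at the origin. So $|v(x)|\le C_1|x|$ there, with $C_1=C_1(G)$.

Fix $\eta\le\frac1{32}$ so small that Lemma \ref{lem:sparse}, with $32\eta$ in place of $\eta$, gives $|U[f](x)|\le\frac14|x|R_0(|x|)$. The hypothesis of (i) forces $R_0(0^+)=\infty$, so we can fix $r_0\le c_*/2$ with $C_1\le\frac14R_0(2r_0)$. Whenever that lemma applies and $|x|\le2r_0$, we then have
\begin{equation}\label{eq:err}
|(U_2-U_1)[f](x)|+|(v_2-v_1)(x)|\le|x|R_0(|x|).
\end{equation}

Let $\delta=\eta r_0/3$. Take $X_0\le\delta$ so small that $T_*\|u\|_\infty\le\delta$; the constant in $T_*$ will depend only on $G$. The support of $1-\theta$ spreads at speed at most $\|u\|_\infty$, as one sees by testing with shrinking cones. Hence $\varphi$ is supported in $\{x_1\le2\delta\}$ for $t\le T_*$. All times below lie in $[0,T_*]$.

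For $|r|\le r_0$ define
\[
J(r,t)=\int_Q\varphi(x,t)\,(r+x_1-x_2)_+\,\dd x .
\]
The integrand is supported in $\{|x|\le2r_0\}$. We may insert a cutoff in $x_1$ between $c_*$ and $\frac32c_*$ without changing it, and so the weak formulation gives, for Lipschitz $r(t)$,
\begin{equation}\label{eq:dJ}
\frac{\dd}{\dd t}J(r(t),t)=\int_{\{x_2-x_1<r(t)\}}\varphi\,\big(\dot r-(u_2-u_1)\big)\,\dd x .
\end{equation}

\emph{Step 2: the inductive statement.} Let $r_n=2^{-n}r_0$. We construct times $0=t_0\le t_1\le\cdots$ such that for $t\ge t_n$,
\begin{equation}\label{eq:Pn}
J(r_k,t)\le\eta r_k^3\quad(0\le k\le n),\qquad J(-r_n,t)=0 .
\end{equation}
For $n=0$ this follows from the support of $\varphi$, since $J(r_0,t)\le\delta(r_0+2\delta)^2\le\eta r_0^3$ and $2\delta<r_0$.

Assume \eqref{eq:Pn} and let $t\ge t_n$. We claim that
\begin{equation}\label{eq:dens}
\int_{|y|<\rho}\varphi\,\dd y\le32\eta\rho^2\qquad\text{for all }\rho\ge r_n/4 .
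\end{equation}
If $\rho\ge r_0/2$, the left side is at most $2\delta\rho$, which suffices. Otherwise choose $k\le n$ with $2\rho\le r_k\le4\rho$. The weight in $J(r_k,t)$ is at least $r_k/2$ on $\{|y|<\rho\}$, so the left side is at most $2\eta r_k^2$. This proves the claim. In the next two steps, $r=r_{n+1}$.

\emph{Step 3: improving the support.} By Lemma \ref{lem:moment}, \eqref{eq:dens}, \eqref{eq:err} and \eqref{eq:R0},
\[
(u_2-u_1)(x)\ge|x|R_0(|x|)\ge c\,r_nR_0(r_n)\qquad\text{for }x\in Q,\ r\le|x|\le2r_0 .
\]
Let $r(t)$ increase from $-r_n$ to $-r$ at the speed $c\,r_nR_0(r_n)$, starting at time $t_n$, and then stay fixed. The region in \eqref{eq:dJ} lies in $\{|x|\ge r\}$, so $J(r(t),t)$ is nonincreasing. Hence $J(-r,t)=0$ for $t\ge t_n+C/R_0(r_n)$.

\emph{Step 4: improving the moment.} Write $\varphi=\varphi_{\rm in}+\varphi_{\rm out}$ with $\varphi_{\rm in}=\varphi\mathbf 1_{\{x_2-x_1<r\}}$. Then
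\[
u=U[1-\varphi_{\rm in}]-U[\varphi_{\rm out}]+v .
\]
The function $\varphi_{\rm out}$ vanishes on $\{|y|<r\}$, so it satisfies the bound \eqref{eq:dens} for \emph{all} $\rho>0$. Thus \eqref{eq:err} holds for $f=\varphi_{\rm out}$ on the whole support of $\varphi_{\rm in}$. Combining this with \eqref{eq:dJ} and \eqref{eq:moment},
\begin{equation}\label{eq:decay}
\frac{\dd}{\dd t}J(r,t)\le-\int_Q\varphi_{\rm in}\,|x|R_0(|x|)\,\dd x\le0 .
\end{equation}

Since $J(-r_n,t)=0$, the weight in $J(r,t)$ is at most $3r$ on the support of $\varphi$. So $J(r,t)\ge\eta r^3$ implies $\int\varphi_{\rm in}\ge\eta r^2/3$. At least $\eta r^2/8$ of this mass lies outside the quarter disc of radius $\sqrt\eta\,r/2$. By \eqref{eq:R0} and \eqref{eq:decay},
\[
\frac{\dd}{\dd t}J(r,t)\le-c\,\eta^{3/2}r^3R_0(r_n)\qquad\text{as long as }J(r,t)\ge\eta r^3 .
\]
Also $J(r,t_n)\le J(r_n,t_n)\le8\eta r^3$. Hence $J(r,t)\le\eta r^3$ for $t\ge t_n+C/R_0(r_n)$, where $C$ depends only on $G$, since $\eta$ does. We have proved \eqref{eq:Pn} for $n+1$, with $t_{n+1}=t_n+C/R_0(r_n)$.

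\emph{Step 5: the total time.} No waiting is needed while $r_{n+1}\ge3X_0/\eta$. Indeed, $\varphi(\cdot,0)$ is supported in $\{x_1\le X_0\}$, so $J(-r_{n+1},0)=0$ and $J(r_{n+1},0)\le\eta r_{n+1}^3$. If $t_n=0$, both quantities are nonincreasing from time zero by the computations in Steps 3 and 4, and we may take $t_{n+1}=0$. Therefore
\[
\sup_nt_n\le C\sum_{r_n<6X_0/\eta}\frac1{R_0(r_n)}\le C'\int_0^{12X_0/\eta}\frac{\dd\rho}{\rho R_0(\rho)}\le T_*
\]
for a suitable constant in $T_*$. Thus $J(-r_n,T_*)=0$ for all $n$, which proves (i).

For (ii), let $r=|x-x'|$ be small and split \eqref{eq:BS} at distance $2r$ from $x$. By (\textbf A1), (\textbf A2) and \eqref{eq:R0},
\[
|u(x)-u(x')|\lesssim\int_0^{3r}G(s)\,\dd s+r\int_r^{c_0}\frac{G(s)}s\,\dd s+r\lesssim rR_0(r).
\]
Since $u_1=0$ on $\{x_1=0\}$, we get $|u_1|\le CXR_0(X)$ on $\{|x_1|\le X\}$ for small $X$. The solution of $\dot X=-CXR_0(X)$ with small $X(0)\in(0,X_0]$ stays positive. Testing the equation with $(X(t)-x_1)_+$, which is allowed because $\theta\in L^1$, shows that $\theta=0$ on $\{|x_1|<X(t)\}$.
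\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}\textup{(ii)}]
By Lemma \ref{lem:G}, for small $\rho$,
\[
R_0(\rho)\ge\int_\rho^{\sqrt\rho}\frac{G(s)}s\,\dd s\gtrsim m(\rho^{-1/2})\log\frac1\rho .
\]
So \eqref{eq:osg} implies the hypothesis of Theorem \ref{thm:weak}(i). Choose a $C^\infty$ Jordan domain $\Omega_0$ with
\[
(X_0,3c_*)\times(0,3c_*)\subset\Omega_0\subset(X_0/2,4c_*)\times(0,4c_*).
\]
We require that $\partial\Omega_0$ meet the wall in one segment, and leave it at each endpoint $(p,0)$ along the graph $x_2=\exp(-1/|x_1-p|)$. Then $E_q<\infty$ for every $q<1$.

Let $\theta_0$ be the extension of $\mathbf 1_{\Omega_0}$ that is odd in $x_1$. By uniqueness the solution remains odd. Its two patches are mirror images with disjoint closures, so they stay away from $\{x_1=0\}$ for $t<T^*$. By the transport theorem, $\theta$ is an odd weak solution. If $T^*>T_*$, Theorem \ref{thm:weak} puts the origin in the closure of both patches at time $T_*$, a contradiction.
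\end{proof}

\section{Global regularity when the Osgood condition fails}\label{sec:global}

We prove Theorem \ref{thm:2}. We first propagate a H\"older tangent vector field, following \cite{Che,BC} (see \cite{Dep} for domains with boundary), and let its exponent decrease in time as in \cite{Elg}. Proposition \ref{prop:ap} then recovers the full $H^2_q$ regularity.

The hypotheses force $\alpha_0=0$, so (\textbf A1) holds for every $\alpha>0$. For $0<\rho\le1$ put
\[
\fm(\rho)=m(1/\rho),\qquad\cR(\rho)=\fm(\rho)\log(e/\rho).
\]
Then $\int_0\frac{\dd\rho}{\rho\cR(\rho)}=\infty$, and $\fm(s)\lesssim(r/s)^{1/12}\fm(r)$ for $s\le r\le1$. The bound \eqref{eq:Gm} holds uniformly for $G_\eps$. Fix $T>0$. By Step 3 of the proof of Theorem \ref{thm:loc}, it suffices to bound $\|z^\eps(t)\|_q$ on $[0,T]$ uniformly in $\eps$. We drop $\eps$ from the notation. Constants may depend on $T$ and $z^0$.

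\subsection{A tangent vector field}
Let $S(t)$ be the union of the closed patches and their reflections in the wall. Let $\Sigma(t)$ be the union of their boundary curves. Choose a $C^{1,1/2}$ defining function $\phi_k$ for each $D_k(0)$, so that $\phi_k=0$ and $\nabla\phi_k\ne0$ on $\partial D_k(0)$. Set $W_0=\nabla^\perp\phi_k$ on $\overline{D_k(0)}$, and $W_0(\bar x)=\overline{W_0(x)}$.

By Lemma \ref{lem:hardy}, the second component of $W_0$ is $O(x_2^{1/3})$ on $\partial D_k(0)$. Comparing a point of $D_k(0)$ with a boundary point directly below it gives the same bound in $D_k(0)$. Hence $W_0\in C^{1/3}(S(0))$.

With $\Phi_t$ the flow map, define $W(\Phi_t(x),t)=\nabla\Phi_t(x)W_0(x)$. Then $\dot W=(\nabla u)W$ along trajectories. The field $W$ is tangent to $\Sigma(t)$ and keeps its reflection symmetry. On $D_k(t)$ it equals $\nabla^\perp(\phi_k\circ\Phi_t^{-1})$, so $\operatorname{div}(\theta W)=0$ in $\RR^2$. For any $C^1$ kernel $k$ and any vector $V$ this gives
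\begin{equation}\label{eq:comm}
\nabla(k*\theta)(x)\,V=\int\nabla k(x-y)\,\big(V-W(y)\big)\,\theta(y)\,\dd y .
\end{equation}

Let $\gamma(t)=\frac13-\frac t{6T}$. Let $A(t)$ solve
\[
\dot A=C_*A\,\cR(\ell),\qquad\ell=A^{-24},
\]
with $A(0)\geq1$ and $C_*$ large. Since $\dot\ell=-24C_*\ell\cR(\ell)$, the function $A$ is finite on $[0,T]$.

\begin{lemma}\label{lem:W}
For $0\le t\le T$ and $x,x'\in S(t)$,
\begin{equation}\label{eq:W}
|W(x)|\le A,\qquad|W(x)-W(x')|\le2A|x-x'|^{\gamma(t)},\qquad\inf_{\Sigma(t)}|W|\ge1/A .
\end{equation}
\end{lemma}

\begin{proof}
These bounds hold at $t=0$ if $A(0)$ is large. For fixed $\eps$ the flow is $C^2$. By continuity, it therefore suffices to prove \eqref{eq:W} on an interval where it holds with $2A$ in place of $A$. The implicit constants below do not depend on $C_*$. Since $\gamma\ge\frac16$,
\begin{equation}\label{eq:small}
A\int_0^\ell\fm(s)s^{\gamma-1}\,\dd s\lesssim A\ell^{1/12}=1/A .
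\end{equation}
For $0<r\le1$, let $u_r$ be generated by the kernel $k_r=(1-\chi(|\cdot|/r))K$. We claim that
\begin{equation}\label{eq:lip}
\|\nabla u_r\|_\infty\lesssim\cR(\ell)+\fm(r).
\end{equation}
The crude bound $\|\nabla u_r\|_\infty\lesssim\cR(r)$ settles the case $r\ge\ell$.

Let $r<\ell$ and $x\in\RR^2$. Let $p$ be a point of $\Sigma$ nearest to $x$, and put $r'=\min\{\ell,\max\{r,|x-p|\}\}$. As $\theta$ is constant on $B(x,|x-p|)$, we have $\nabla u_r(x)=\nabla u_{r'}(x)$. We may thus assume $r'<\ell$. Let $v=u_{r'}-u_\ell$. On the support of its kernel, $|p-y|\le3|x-y|$. So \eqref{eq:comm} and \eqref{eq:small} give
\[
|\nabla v(x)W(p)|\lesssim1/A\lesssim|W(p)| .
\]
Moreover $\operatorname{div}v=0$. The curl of a kernel of the form \eqref{eq:BS} has size $|G'(\rho)|/\rho$, so $|\operatorname{curl}v|\lesssim\fm(r')$ by \eqref{eq:Gm}. A trace-free $2\times2$ matrix is controlled by its antisymmetric part and its action on one unit vector. This proves \eqref{eq:lip}.

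Splitting $u=u_\ell+(u-u_\ell)$ and using \eqref{eq:comm}--\eqref{eq:lip}, we get $|\dot W|\lesssim\cR(\ell)|W|+1/A$ on $S$. This gives the first and third bounds in \eqref{eq:W} when $C_*$ is large.

Now let $x,x'\in S$ be particles with $r=|x-x'|\le1$. Since $\|u-u_r\|_\infty\lesssim r\fm(r)$, \eqref{eq:lip} gives $|\dot r|\lesssim r(\cR(\ell)+\fm(r))$. By \eqref{eq:comm},
\[
|\nabla(u-u_r)(x)W(x)|\lesssim A\int_0^r\fm(s)s^{\gamma-1}\,\dd s\lesssim Ar^\gamma\fm(r),
\]
and likewise at $x'$. We have $|\nabla^2k_r(y)|\lesssim\fm(r)(r+|y|)^{-3}$ for $|y|\le3$, and $|\nabla^2k_r|\lesssim1$ elsewhere. Applying \eqref{eq:comm} at $x$ and at $x'$ with $V=W(x)$,
\[
|(\nabla u_r(x)-\nabla u_r(x'))W(x)|\lesssim Ar\,\fm(r)\int_0^\infty(r+s)^{\gamma-2}\,\dd s+Ar\lesssim Ar^\gamma\fm(r).
\]
The remaining term $\nabla u_r(x')(W(x)-W(x'))$ is bounded by \eqref{eq:lip}. Altogether, $Y=|W(x)-W(x')|\,r^{-\gamma(t)}$ satisfies
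\[
\dot Y\le CA\big(\cR(\ell)+\fm(r)\big)-\frac Y{6T}\log\frac1r .
\]
If $Y>2A$, then $r<1$ by the first bound in \eqref{eq:W}. Since $\fm(r)=o(\log\frac1r)$, we then have $\dot Y\le C'A\cR(\ell)\le2\dot A$ for large $C_*$. Hence $Y\le2A$ persists.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
The flow stretches arc length by the factor $|W|/|W_0|$, and $\bt=\pm W/|W|$. By Lemma \ref{lem:W}, the stretching factors are bounded above and below, and $\bt$ is uniformly $\frac16$-H\"older. By symmetry,
\[
|h'|=\frac{|W(x)-W(\bar x)|}{2|W(x)|}\lesssim h^{1/6}.
\]
For $r=|x-x'|\le1$ we have $|u(x)-u(x')|\lesssim r\cR(r)$. As $\int_0\frac{\dd\rho}{\rho\cR(\rho)}=\infty$, particles that are initially a fixed distance apart stay uniformly apart on $[0,T]$. By $(\star)$, $\cB(z(t))$ is bounded. Thus \eqref{eq:low} holds with $\beta=\gamma=\frac16$.

Take $\alpha<\frac16$. Proposition \ref{prop:ap}, \eqref{eq:dE} and Gr\"onwall's inequality bound $E_{q_1}$ on $[0,T]$, where $q_1=\min\{q,\frac16\}$. Lemma \ref{lem:hardy} then gives \eqref{eq:low} with $\beta=\beta_{q_1}$, which in turn bounds $E_{q_2}$ for $q_2=\min\{q,\beta_{q_1}\}$. Since $1-\beta_p=\frac23(1-p)$, we reach $q$ after finitely many steps. \qed

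\appendix
\section{Proofs of Propositions \ref{prop:ap} and \ref{prop:uniq}}\label{sec:app}

\subsection{Proof of Proposition \ref{prop:ap}}\label{app:ap}
Working directly with the curvature and a regularized kernel is in the spirit of \cite{JZ}. Put $\varsigma=\min\{\beta,2\gamma\}-\alpha>0$. Implicit constants may depend on $M$.

\emph{Step 1: localization.} Fix a small $\ell$ depending on $M,\beta,\gamma$. Split $R_\eps=R+R^{\rm far}$, where $R=\chi(|\cdot|/\ell)R_\eps$. The field $v$ generated by $R^{\rm far}$ through \eqref{eq:contour} is bounded in $C^3$ on bounded sets, and $v_2$ is odd in $x_2$. Thus $|v_2|+|\partial_1^2v_2|\lesssim h$, and
\[
|\bn\cdot\partial_s^2v|=|\bn\cdot\nabla^2v(\bt,\bt)+\kappa\,\bn\cdot(\nabla v)\bn|\lesssim h+|h'|+|\kappa| .
\]
As $q\le\beta$, the field $v$ satisfies all the required bounds.

Since $|x-y|\le|x-\bar y|$, only points within distance $\ell$ of each other interact through $R$. For small $\ell$, two boundary points within distance $3\ell$ lie on the same curve $z$. Call them $z(s)$ and $z(\sigma)$, in arc length. Then $d=|s-\sigma|\lesssim\ell$, and $\bt$ varies by less than $\frac1{10}$ along the joining arc $I$. We consider only such pairs. Write
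\[
h_+=\max\{h(s),h(\sigma)\},\qquad h_-=\min\{h(s),h(\sigma)\},\qquad\omega=|h'(s)|+|h'(\sigma)| .
\]
Then $|z(s)-z(\sigma)|\approx d$ and $|z(s)-\bar z(\sigma)|\approx d+h_+$. Also
\begin{equation}\label{eq:omega}
\omega\lesssim h_+^\beta,\qquad\omega^2\lesssim h_+^{1+q}\big(\mu(s)+\mu(\sigma)\big).
\end{equation}
If $|z(s)-\bar z(\sigma)|\le3\ell$, or if $h_+\le d$, then $h_+\lesssim\ell$. In that case $\bt$ is close to one of $(\pm1,0)$ on all of $I$, and
\begin{equation}\label{eq:flat}
|\bt(s)-\bt(\sigma)|+|\bt(s)-\bar\bt(\sigma)|\lesssim\omega .
\end{equation}
Finally, $h^{1-\beta}$ is $M$-Lipschitz. For small $\ell$ this gives
\begin{equation}\label{eq:height}
h_+-h_-\lesssim d\,h_+^\beta,\qquad\text{and}\qquad\tfrac12h_+\le h\le2h_+\ \text{on }I\ \text{ if }d\le h_+ .
\end{equation}

\emph{Step 2: formulas.} Up to the factor $-a_k$, the remaining velocity on $z$ is $V_z+V_{\bar z}$, where
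\[
V_y(s)=\int R(Z)\,y'(\sigma)\,\dd\sigma,\qquad Z=z(s)-y(\sigma).
\]
Write $y''=\kappa(\sigma)\bn_y$, where $\bn_z=\bn(\sigma)$ and $\bn_{\bar z}=\bar\bn(\sigma)$. Below, $\bt$ and $\bn$ are evaluated at $s$, and we put $S=\bn\cdot y'$ and $D=\partial_s+\partial_\sigma$. Since $\int\nabla R\cdot y'\,\dd\sigma=0$, the contributions of $V_y$ to $\lambda$ and $\nu$ are
\begin{equation}\label{eq:lamnu}
\lambda_y=-\int(\nabla R\cdot\bn)\,S\,\dd\sigma,\qquad\nu_y=\int(\nabla R\cdot\bt)\,S\,\dd\sigma .
\end{equation}
Integration by parts gives $\partial_s^2V_y=\int\big[(D^2R)y'+(DR+\partial_sR)y''\big]\dd\sigma$. Therefore
\[
\bn\cdot\partial_s^2V_y=-\lambda_y\kappa(s)+\int\big[(A_y+B_y)\kappa(\sigma)+P_y\big]\dd\sigma,
\]
where
\begin{align*}
A_y&=\tfrac12\,\nabla R\cdot(\bt+y')\,(\bn\cdot\bn_y),\\
B_y&=\tfrac32\,\nabla R\cdot(\bt-y')\,(\bn\cdot\bn_y)-(\nabla R\cdot\bn_y)\,S,\\
P_y&=\nabla^2R(\bt-y',\bt-y')\,S .
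\end{align*}
Let $A,B,P$ be the sums over $y\in\{z,\bar z\}$. Because $R$ is radial, $A(\sigma,s)=-A(s,\sigma)$.

\emph{Step 3: kernel bounds.} Let $y=z$, and let $o\lesssim\min\{d^\gamma,\int_I|\kappa|\}$ be the oscillation of $\vartheta$ on $I$. Writing $Z$ as an integral of the tangent over $I$, we find
\[
|Z\cdot(\bt-y')|\lesssim d\,o^2,\qquad|Z\cdot\bn|+|Z\cdot\bn_y|\lesssim d\,o,\qquad|S|+|\bt-y'|\lesssim o .
\]
The vector $\nabla R$ is a multiple of $Z$. For $y=\bar z$, \eqref{eq:flat} gives $|S|+|\bt-y'|\lesssim\omega$. Hence
\begin{equation}\label{eq:crude}
\begin{gathered}
|A|\lesssim d^{-1-\alpha},\qquad|B|+|(\nabla R\cdot\bn)S|\lesssim d^{\varsigma-1},\\
|P_z|\lesssim d^{\varsigma-2}\int_I|\kappa|,\qquad|P_{\bar z}|\lesssim(d+h_+)^{-2-\alpha}\omega^3 .
\end{gathered}
\end{equation}
If $h_+\le d$, then by \eqref{eq:flat} the last bound also holds for $P_z$.

It follows that $\lambda$ is bounded. The integrand of $\nu_y$ is $O(d^{-\alpha}\cM\kappa(s))$ for $y=z$ and $O(d^{\varsigma-1})$ for $y=\bar z$, which gives the bound on $\nu$. The second component of $V_z+V_{\bar z}$ is
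\[
\int\big[R(z(s)-z(\sigma))-R(z(s)-\bar z(\sigma))\big]h'(\sigma)\,\dd\sigma .
\]
The bracket is $O(\min\{d^{-\alpha},h(s)d^{-1-\alpha}\})$, and $|h'(\sigma)|\lesssim(h(s)+d)^\beta$. Since $\beta>\alpha$, the integral is $O(h(s))$.

We also need the cancellation between the curve and its image. Regard $A_z,B_z,P_z$ as functions of the vectors $z(s)$ and $\bt$, with $\bn$ the rotation of $\bt$ by $\pi/2$. Each is linear in $\bn$, and reflection reverses rotations. So the term with $y=\bar z$ equals \emph{minus} the term with $y=z$ evaluated at $(\bar z(s),\bar\bt)$.

Suppose $h_+\le d$, and apply the mean value theorem on the segment from $(z(s),\bt)$ to $(\bar z(s),\bar\bt)$. On this segment the first component of $Z$ is fixed and has size $\approx d$, while $|S|+|\bt-z'(\sigma)|\lesssim\omega$. We obtain
\begin{equation}\label{eq:cancel}
|A|+|B|\lesssim d^{-1-\alpha}\Big(\frac{h(s)}d+h(s)^\beta\Big),\qquad|P|\lesssim d^{-2-\alpha}\omega^2\Big(\frac{h(s)}d+h(s)^\beta\Big).
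\end{equation}

\emph{Step 4: the weighted estimate.} Let $f=\kappa h^{-q}$, so that $|f|\le\mu$. It remains to bound
\begin{equation}\label{eq:bil}
\iint_{h(s)>0}f(s)\Big[\Big(\frac{h(\sigma)}{h(s)}\Big)^q(A+B)\,f(\sigma)+h(s)^{-q}P\Big]\dd\sigma\,\dd s .
\end{equation}

\emph{The region $h_+\le2h_-$.} By antisymmetry, we may replace the factor multiplying $A$ by half the difference of $(h(\sigma)/h(s))^q$ and its reciprocal. By \eqref{eq:height} this difference is $O(\min\{1,d\,h_+^{\beta-1}\})$. Its product with $A$ is $O(d^{\beta-\alpha-1})$: use \eqref{eq:crude} if $d\le h_+$, and \eqref{eq:cancel} otherwise. The kernel $B$ is $O(d^{\varsigma-1})$.

If $d\le h_+$, then \eqref{eq:height} gives $\int_I|\kappa|\lesssim d\,h_+^q\cM\mu(s)$, so $h(s)^{-q}|P_z|\lesssim d^{\varsigma-1}\cM\mu(s)$. For $P_z$ with $d>h_+$, and for $P_{\bar z}$, \eqref{eq:omega} gives
\[
h(s)^{-q}(d+h_+)^{-2-\alpha}\omega^3\lesssim d^{\varsigma-1}\big(\mu(s)+\mu(\sigma)\big).
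\]

\emph{The region $h_+>2h_-$.} Here \eqref{eq:height} gives $d>h_+$ and $h_+/d\lesssim h_+^\beta$. Since $q\le\beta<1$,
\[
h(s)^{-q}\Big(\frac{h(s)}d+h(s)^\beta\Big)\lesssim h_+^{\beta-q}.
\]
By \eqref{eq:cancel} and \eqref{eq:omega}, we conclude that
\[
\Big(\frac{h(\sigma)}{h(s)}\Big)^q(|A|+|B|)\lesssim d^{\varsigma-1},\qquad h(s)^{-q}|P|\lesssim d^{\varsigma-1}\big(\mu(s)+\mu(\sigma)\big).
\]

The kernel $d^{\varsigma-1}$ is integrable. Young's inequality, the maximal theorem and Lemma \ref{lem:hardy} bound \eqref{eq:bil} by $C\|\mu\|_{L^2}^2\lesssim E_q$. \qed

\subsection{Proof of Proposition \ref{prop:uniq}}
We compare constant-speed parametrizations in $H^1$. This method was used in the plane in \cite{CCG}, and Chen and Sun \cite{CS} carried it out for $H^2$ patches with $0<\alpha<1$. Our estimates for $y=z$ are close to theirs. The additional difficulty is the term $y=\bar z$.

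Let $z$ and $\tilde z$ be two solutions. It suffices to show that they agree for a short time. We write $\delta X=\tilde X-X$ and suppress the index of the curve. Both solutions satisfy \eqref{eq:low} with $\beta=\beta_q$ and $\gamma=\frac12$.

\emph{Step 1: reduction.} Let $\eps\to0$ in \eqref{eq:lamnu}, using dominated convergence. We see that $u\circ z\in H^1$, that $\lambda$ is bounded, and that the regularized $\lambda$ and $\nu$ converge in $L^2$. Write $\partial_tz=u(z)+w\,\partial_\zeta z$ and $L=|\partial_\zeta z|$. Differentiating in $\zeta$ gives
\begin{equation}\label{eq:gauge}
\frac{\dot L}L=\int_\TT\lambda\,\dd\zeta,\qquad\partial_\zeta w=\frac{\dot L}L-\lambda,\qquad\partial_t\vartheta=\nu+w\,\partial_\zeta\vartheta .
\end{equation}
In particular $w$ is Lipschitz in $\zeta$. After time-dependent shifts of $\zeta$, we may assume that $w(0,t)=\tilde w(0,t)=0$, that $z=\tilde z$ at $t=0$, and that $\zeta=0$ is initially a highest point of the curve. For a short time, $h(0,t)$ stays bounded below, $\delta z$ is small in $C^1$, and $\|\delta z\|_\infty\le\ell$, with $\ell$ as in Section \ref{app:ap}. Put
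\[
e=\delta\vartheta,\qquad H=h+\tilde h,\qquad\psi=\cM(\mu+\tilde\mu),\qquad b=\int_{D_k}x\,\dd x,
\]
and let $\cD^2$ be the sum over all curves of $\|e\|_{L^2}^2+|\delta L|^2+|\delta b|^2$. Note that $\psi$ is bounded in $L^2$, and that $|\partial_\zeta\vartheta|+|\partial_\zeta\tilde\vartheta|\lesssim H^q\psi$.

We have $|\partial_\zeta\delta z|\lesssim|e|+|\delta L|$, so the two curves agree up to a translation and an error $O(\cD)$. They enclose equal areas, so $\delta b$ controls the translation. Thus $\|\delta z\|_\infty\lesssim\cD$, and hence $|D_k\triangle\tilde D_k|\lesssim\cD$. Since $\dot b=\int_{D_k}u$ and $K$ is locally integrable, $|\delta\dot b|\lesssim\cD$.

We shall prove
\begin{equation}\label{eq:claims}
\int_\TT e\,\delta\nu\,\dd\zeta\lesssim\cD^2,\qquad\Big|\int_\TT\delta\lambda\Big|\lesssim\cD,\qquad\Big|\int_0^\zeta\delta\lambda\Big|\lesssim\big(1+H(\zeta)^{-\alpha}\big)\cD .
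\end{equation}
Given these, \eqref{eq:gauge} yields $|\delta\dot L|\lesssim\cD$ and $|\delta w|\lesssim(1+H^{-\alpha})\cD$. As $q>\alpha$, we get $\|\delta w\,\partial_\zeta\tilde\vartheta\|_{L^2}\lesssim\cD$. Therefore
\[
\frac12\frac{\dd}{\dd t}\|e\|_{L^2}^2=\int_\TT\Big(e\,\delta\nu+e\,\delta w\,\partial_\zeta\tilde\vartheta-\frac12e^2\partial_\zeta w\Big)\dd\zeta\lesssim\cD^2,
\]
and Gr\"onwall's inequality gives $\cD=0$.

It is enough to prove \eqref{eq:claims} for $R_\eps$, uniformly in $\eps$. The far part contributes $O(\cD)$ to $\delta\lambda$ and $\delta\nu$ in $L^2$, by \eqref{eq:contour}. It remains to treat $\lambda_y$ and $\nu_y$.

\emph{Step 2: the estimate for $\nu_y$.} We now use the parameters $\zeta,\eta\in\TT$, with $d=|\zeta-\eta|$, $D=\partial_\zeta+\partial_\eta$ and $Z=z(\zeta)-y(\eta)$. Write $R(Z)=\hat R(\varrho)$, where $\varrho=\rho^2=|Z|^2$. Then $|\hat R^{(j)}(\varrho)|\lesssim\rho^{-2j-\alpha}$ for $j\le2$, and
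\[
\nu_y=\int_\TT S\,\partial_\zeta\hat R(\varrho)\,\dd\eta,\qquad S=\sin\big(\pm\vartheta(\eta)-\vartheta(\zeta)\big),
\]
with the plus sign for $y=z$. For $0<\tau<1$ put
\[
\varrho_\tau=\rho_\tau^2=(1-\tau)\varrho+\tau\tilde\varrho,\qquad S_\tau=(1-\tau)S+\tau\tilde S,\qquad\varpi=(\tau(1-\tau))^{-1/2}.
\]
Then $d\lesssim\rho_\tau$ and $\rho+\tilde\rho\lesssim\varpi\rho_\tau$. Also $(1-\tau)\rho^p+\tau\tilde\rho^p\le\rho_\tau^p$ for $0<p\le2$, so that $|\partial_\zeta\hat R(\varrho_\tau)|\lesssim\rho_\tau^{-1-\alpha}$. Only pairs with $\rho_\tau\le\ell$ contribute, and for them $\rho,\tilde\rho\le3\ell$. Differentiating in $\tau$ and integrating by parts in $\eta$,
\begin{gather*}
\delta\nu_y=\int_0^1\!\int_\TT\big[\delta S\,\partial_\zeta\hat R(\varrho_\tau)+I_\tau\big]\dd\eta\,\dd\tau,\\
I_\tau=S_\tau\big[\hat R''(\varrho_\tau)\,D\varrho_\tau\,\delta\varrho+\hat R'(\varrho_\tau)\,D\delta\varrho\big]+\hat R'(\varrho_\tau)\,\delta\varrho\,\partial_\eta S_\tau .
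\end{gather*}
Let $e_*=|e(\zeta)|+|e(\eta)|$ and $\psi_*=1+\psi(\zeta)+\psi(\eta)$. Let $e_\pm=\pm e(\eta)-e(\zeta)$.

For $y=z$ and the joining parameter interval $I$, we have
\begin{align*}
\varrho&=L^2\int_I\!\int_I\cos\big(\vartheta(\xi)-\vartheta(\xi')\big)\,\dd\xi\,\dd\xi',\\
D\varrho&=2L^2\int_\eta^\zeta\big[\cos(\vartheta(\xi)-\vartheta(\zeta))-\cos(\vartheta(\xi)-\vartheta(\eta))\big]\dd\xi .
\end{align*}
All these angle differences are $O(d^{1/2})$, and $\int_I|e|\le d^{1/2}\cD$. Hence
\begin{gather*}
|\delta\varrho|\lesssim d^2\cD,\qquad|D\varrho_\tau|\lesssim d^2,\qquad|D\delta\varrho|\lesssim d\,\cD+d^{3/2}e_*,\\
|S_\tau|\lesssim\min\{d^{1/2},d\,\psi(\zeta)\},\qquad|\partial_\eta S_\tau|\lesssim\psi_*,\qquad|\delta S-e_\pm|\lesssim d\,e_* .
\end{gather*}

For $y=\bar z$, we have $D\varrho=2Z\cdot DZ$. By \eqref{eq:omega} and \eqref{eq:flat},
\[
|S|+|DZ|\lesssim\omega\lesssim\min\{\rho^q,\rho^{(1+q)/2}\psi_*^{1/2}\},
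\]
and similarly for $\tilde z$. Also $|\delta Z|\lesssim\cD$ and $|D\delta Z|\lesssim\cD+e_*$. The angles in $S$ and $\tilde S$ lie within $O(\omega+\tilde\omega)$ of the same multiple of $2\pi$. With $\Omega=\min\{\rho_\tau^q,\rho_\tau^{(1+q)/2}\psi_*^{1/2}\}$, we obtain
\begin{gather*}
|\delta\varrho|\lesssim\varpi\rho_\tau\cD,\qquad|D\varrho_\tau|\lesssim\rho_\tau\Omega,\qquad|D\delta\varrho|\lesssim\varpi\big[\Omega\cD+\rho_\tau(\cD+e_*)\big],\\
|S_\tau|\lesssim\Omega,\qquad|\partial_\eta S_\tau|\lesssim\rho_\tau^q\psi_*,\qquad|\delta S-e_\pm|\lesssim\varpi\rho_\tau^qe_* .
\end{gather*}

In both cases, multiplying out gives
\begin{gather*}
|I_\tau|+\big|(\delta S-e_\pm)\,\partial_\zeta\hat R(\varrho_\tau)\big|\lesssim\varpi\,d^{q-\alpha-1}(\cD\psi_*+e_*),\\
|D\hat R(\varrho_\tau)|\lesssim d^{q-\alpha-1}.
\end{gather*}
Since $\varrho_\tau$ is symmetric in $(\zeta,\eta)$ and $\int\partial_\eta\hat R(\varrho_\tau)\,\dd\eta=0$, the remaining term is
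\[
\iint e(\zeta)\,e_\pm\,\partial_\zeta\hat R(\varrho_\tau)\,\dd\eta\,\dd\zeta=\iint\Big(\pm\frac12e(\zeta)e(\eta)-e(\zeta)^2\Big)D\hat R(\varrho_\tau)\,\dd\eta\,\dd\zeta .
\]
Both $d^{q-\alpha-1}$ and $\varpi$ are integrable. Young's inequality gives the first bound in \eqref{eq:claims}.

\emph{Step 3: the estimate for $\lambda_y$.} For $y=z$ we have $\lambda_z=-2L\int\hat R'(\varrho)(Z\cdot\bn)S\,\dd\eta$. For both solutions, $|S|+|Z\cdot\bn|/d\lesssim\min\{d^{1/2},d\,\psi(\zeta)\}$. Moreover
\[
|\delta\hat R'(\varrho)|\lesssim d^{-2-\alpha}\cD,\qquad|\delta(Z\cdot\bn)|\lesssim d\big(\cD+\cM e(\zeta)\big),\qquad|\delta S|\le e_* .
\]
Thus
\[
|\delta\lambda_z(\zeta)|\lesssim(1+\psi(\zeta))\int_\TT d^{-\alpha}\big(\cD+\cM e(\zeta)+e_*\big)\,\dd\eta,
\]
and so $\|\delta\lambda_z\|_{L^1}\lesssim\cD$.

For $y=\bar z$, let $V=V_{\bar z}=\int\hat R(\varrho)\,\partial_\eta\bar z\,\dd\eta$. Interpolate $\varrho$ and $\partial_\eta\bar z$ linearly as before, and use $\rho_\tau\gtrsim d+H(\zeta)/\varpi$. This gives
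\[
|\delta V(\zeta)|\lesssim\int_0^1\!\int_\TT\big(\varpi\rho_\tau^{-1-\alpha}\cD+\rho_\tau^{-\alpha}|\partial_\eta\delta z|\big)\dd\eta\,\dd\tau\lesssim H(\zeta)^{-\alpha}\cD\int_0^1\varpi^{1+\alpha}\,\dd\tau\lesssim H(\zeta)^{-\alpha}\cD .
\]
With $\Pi=\bt/L$ we have $\lambda_{\bar z}=\Pi\cdot\partial_\zeta V$. Therefore
\[
\int_0^\zeta\delta\lambda_{\bar z}=\int_0^\zeta\delta\Pi\cdot\partial_\zeta\tilde V+\big[\Pi\cdot\delta V\big]_0^\zeta-\int_0^\zeta\partial_\zeta\Pi\cdot\delta V .
\]
The first integral is $O(\cD)$, because $\partial_\zeta\tilde V$ is bounded by Step 3 of Section \ref{app:ap}. The last is $O(\cD)$, because $|\partial_\zeta\Pi|\lesssim H^q\psi$ and $q>\alpha$. The boundary term is $O((1+H(\zeta)^{-\alpha})\cD)$, and it vanishes over a full period. This proves \eqref{eq:claims}. \qed

\end{document}
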